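\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HHH}{\dot{\mathcal{H}}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\bE}{\overline{\mathcal{E}}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Imax}{I_{\max}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Scattering and blow-up rates for supercritical waves]{Scattering of global solutions and blow-up rate of the critical norm for radial supercritical wave equations on $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the wave equation on $\RR^3$ with a power nonlinearity of degree $p>5$. In the defocusing case we prove that every global solution with data in the critical Sobolev space scatters, with no a priori bound, and that if the maximal time of existence $T$ is finite, then the critical norm is at least $c|\log(T-t)|^{1/2}$. In the focusing case the same dichotomy holds whenever $|x|^{2/(p-1)}w$ is bounded from one side, and the rate is attained for odd $p\geq7$. For general focusing solutions we obtain explicit lower bounds outside a small set of times. The proof combines local energy estimates with integration along characteristics.
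\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an energy-supercritical wave equation, no conservation law controls the critical norm, and scattering for large data is usually proved under a bound on this norm. We show here that, for radial solutions in dimension $3$, the energy can nevertheless be used to exclude growth of the critical norm in infinite time and to measure its growth in finite time. The equation is
\begin{equation}\label{NLW}
\partial_{tt}w-\Delta w=\iota|w|^{p-1}w,\qquad \vec w(0):=(w,\partial_tw)(0)=(w_0,w_1),
\end{equation}
where $x\in\RR^3$, $w$ is real and radial, $p>5$, and $\iota=-1$ (defocusing) or $\iota=+1$ (focusing). Let
$$m=\frac{p-1}{2}>2,\qquad a=\frac1m<\frac12,\qquad s_c=\frac32-a.$$
The scaling $w\mapsto\lambda^aw(\lambda t,\lambda x)$ preserves the equation and the norm of $\HHH^{s_c}=\dot H^{s_c}\times\dot H^{s_c-1}$. It also preserves the norm
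$$\|(w_0,w_1)\|_{\LLL^m}=\Big(\int_0^\infty|r\partial_rw_0|^m+|rw_1|^m\,dr\Big)^{1/m}.$$
The closure $\LLL^m$ of radial test functions for this norm contains the radial elements of $\HHH^{s_c}$. We treat both spaces together, and let
$$(X,q)=(\HHH^{s_c},2)\qquad\text{or}\qquad(X,q)=(\LLL^m,m).$$
Radial data in $X$ generate a solution on a maximal interval $\Imax=(T_-,T_+)$. It \emph{scatters} forward in time if $T_+=\infty$ and $\|\vec w(t)-\vec w_L(t)\|_X\to0$ as $t\to\infty$, for some free wave $w_L$.

Solutions that are bounded in $\HHH^{s_c}$ scatter: see \cite{KM} for $\iota=-1$, \cite{KV} for the extension to nonradial data, and \cite{DKM} for $\iota=+1$. Duyckaerts and Roy \cite{DR} strengthened this to
\begin{equation}\label{known}
w\text{ does not scatter forward in time}\ \Longrightarrow\ \lim_{t\to T_+}\|\vec w(t)\|_X=\infty
\end{equation}
for $X=\HHH^{s_c}$, and Duyckaerts and Yang \cite{DY} proved \eqref{known} for $X=\LLL^m$. To our knowledge this is the best available result. Two questions are raised in \cite{DY}: whether a global solution can fail to scatter, and whether the limit in \eqref{known} has an explicit rate. We answer both in the defocusing case.

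\begin{thm}\label{T1}
Assume $p>5$ and $\iota=-1$. Let $w$ be a solution of \eqref{NLW} with radial data in $X$. Then:
\begin{itemize}
\item either $T_+=\infty$ and $w$ scatters forward in time,
\item or $T_+<\infty$ and, for all $t$ close to $T_+$,
\begin{equation}\label{rate}
\|\vec w(t)\|_X\geq c\,|\log(T_+-t)|^{1/q},
\end{equation}
where $c>0$ depends only on $p$.
\end{itemize}
\end{thm}

In the focusing case the estimates involve the scale-invariant quantities
$$\Lambda(t)=\min\Big(\sup_x|x|^aw(t,x),\ \sup_x\big(-|x|^aw(t,x)\big)\Big),\qquad\Lambda^*(t)=\sup_{0\leq s\leq t}\Lambda(s).$$
One has $0\leq\Lambda(t)\lesssim\|\vec w(t)\|_X$, and $\Lambda(t)$ is large only if $|x|^aw(t)$ takes large values of both signs.

\begin{thm}\label{T2}
Assume $p>5$ and $\iota=+1$. Let $w$ be a solution of \eqref{NLW} with radial data in $X$ that does not scatter forward in time. The following holds, with $c,C,\kappa>0$ depending only on $p$.
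\begin{enumerate}[(a)]
\item If $T_+<\infty$, then for all $t$ close to $T_+$,
\begin{equation}\label{rateF}
\|\vec w(t)\|_X\geq e^{-C(1+\Lambda^*(t))^p}\,|\log(T_+-t)|^{1/q}.
\end{equation}
Moreover,
\begin{equation}\label{loglog}
\|\vec w(t)\|_X\geq c\,\big(\log|\log(T_+-t)|\big)^{1/p}
\end{equation}
for all $t$ close to $T_+$ outside a set $\BBB$ such that
$$\int_{\BBB\cap[0,t]}\frac{ds}{T_+-s}=O\Big(|\log(T_+-t)|^{1-\frac1{p-1}}\Big).$$
\item If $T_+=\infty$, then for every $M$ the set $\{s\in[0,t]:\Lambda(s)\leq M\}$ has measure $o(t)$. If in addition $(w_0,w_1)\in\dot H^1\times L^2$, then
$$\Lambda(t)\geq c\,(\log t)^{1/p}$$
for all large $t$ outside a set $\BBB$ with $|\BBB\cap[0,t]|=O(t^{1-\kappa})$.
\end{enumerate}
\end{thm}

The next statement is an immediate consequence.

\begin{cor}\label{C1}
Assume $p>5$ and $\iota=+1$. If $|x|^aw$ is bounded from above, or bounded from below, on $[0,T_+)\times\RR^3$, then the conclusion of Theorem \ref{T1} holds, with $c$ depending on $p$ and on this bound.
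\end{cor}

This covers all solutions whose linear evolution is nonnegative, for instance those with $w_0=0$ and $w_1\geq0$ of any size, as well as their small perturbations (Remark \ref{R:pos}). The exponent $1/q$ cannot be improved.

\begin{prop}\label{P:sharp}
Let $p\geq7$ be an odd integer and $\iota=+1$. There is a radial solution with smooth compactly supported data such that $T_+<\infty$, $|x|^aw$ is bounded, and $\|\vec w(t)\|_X\approx|\log(T_+-t)|^{1/q}$ as $t\to T_+$, for both choices of $(X,q)$.
\end{prop}

By Theorem \ref{T1}, the conjecture that all radial defocusing solutions scatter is equivalent to their global existence. We do not prove global existence. Defocusing blow-up is known for certain systems in dimension $3$ \cite{TaoSys} and, very recently, for the real scalar equation in dimensions at least $4$ \cite{CIP,SWZ}, but not for \eqref{NLW}. In the focusing case we have not been able to remove the one-sided bound from Corollary \ref{C1}. Without it, Theorem \ref{T2} complements \eqref{known} but does not contain it, because of the exceptional times. Note that some decay of the data is needed for global solutions to scatter: see \cite{KS} for global solutions with infinite critical norm.

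A logarithmic lower bound for a critical norm was first obtained by Merle and Rapha\"el \cite{MR} for the Schr\"odinger equation, and we borrow from them the idea of counting the scales that contribute to the norm. Rates along a sequence of times are known for the Navier--Stokes equations \cite{TaoNS} and for the supercritical heat equation \cite{BMT}. For the latter, Souplet \cite{Sou} used smallness in a Morrey space to prove the decay of global solutions, which is a parabolic counterpart of our results for $T_+=\infty$.

\medskip

The proof uses no profile decomposition. Suppose that the scale-invariant energy of $\vec w(t_1)$ is small at some scale $R$. It then stays small on average over a time interval of length comparable to $R$. In the focusing case this follows from a localized form of Levine's concavity argument \cite{Lev}. The main step is to find in this interval a \emph{regular time} $t_0$, at which $|x|^a|w|$ is small in the region $|t-t_0|\leq|x|\leq R/2$. Every incoming light ray that reaches the origin after $t_0$ stays in the region $|x|\geq|t-t_0|$ until it enters the forward cone of $(t_0,0)$. Smallness therefore propagates to this cone, and $w$ can neither blow up nor fail to scatter. Since $p>5$, the energy is automatically small at large scales, which settles the global case. If $T_+<\infty$, it cannot be small at any scale between $T_+-t_1$ and a fixed constant, which gives the logarithm.

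In the defocusing case, regular times are provided by a Morawetz estimate \cite{Mor}. In the focusing case we integrate the equation in the direction of decreasing $r$, and show that at most times $w$ is either small or close to a singular stationary solution that oscillates with growing amplitude. This is the origin of $\Lambda$.

Several ingredients come from earlier work. Selecting a good time from an integrated estimate goes back to Leray \cite{Ler}. Pointwise bounds from the representation formula were used for radial waves in \cite{Str,KM}, and the identity \eqref{law} below is the basis of the inward and outward energies of \cite{Shen}. The maximal function is used in this setting in \cite{DY}, and the comparison with singular stationary solutions is due to \cite{DKM}. The envelope $\mu^*$ is modelled on Tao's frequency envelopes.

Section \ref{S:prelim} contains preliminaries and two smallness criteria. The energy estimates are in Section \ref{S:energy}, and regular times are constructed in Section \ref{S:regular}. Sections \ref{S:global} and \ref{S:finite} treat the cases $T_+=\infty$ and $T_+<\infty$. Proposition \ref{P:sharp} is proved in the appendix.

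\subsection*{Notation}
The constants $c$, $C$ and those implicit in $\lesssim$ and $\approx$ depend only on $p$, unless a subscript indicates otherwise. We denote by $\MMM$ the uncentered Hardy--Littlewood maximal operator on $\RR$. We fix
$$\kappa=\frac{1-2a}{p^3},\qquad\beta=(p+1)\kappa,\qquad\text{so that}\qquad\beta<1-2a,\quad p\beta<a.$$

\section{Preliminaries}\label{S:prelim}

\subsection{Local well-posedness}

\begin{prop}[\cite{KM,DR,DY}]\label{P:LWP}
The radial subspace of $\HHH^{s_c}$ embeds continuously in $\LLL^m$, and $\|(w_0,w_1)\|_{\LLL^m}\approx\|\partial_r(rw_0)\|_{L^m(dr)}+\|rw_1\|_{L^m(dr)}$. The maximal solution with radial data in $X$ has the following properties.
\begin{enumerate}[(a)]
\item $\vec w\in C(\Imax,X)$, and $r|w|^p\in L^1(J,L^m(dr))$ for all compact $J\subset\Imax$.
\item If $r|w|^p\in L^1([t',T_+),L^m(dr))$ and $w\in L^{4m}([t',T_+)\times\RR^3)$ for some $t'\in\Imax$, then $T_+=\infty$ and $w$ scatters forward in time.
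\end{enumerate}
\end{prop}

For the first sentence see \cite[Lemmas 3.2 and 3.3]{DR}. For $X=\LLL^m$, the rest is \cite[Theorem 2]{DY}, with scattering following from Duhamel's formula. For $X=\HHH^{s_c}$ see \cite[Section 2.1]{DR}. In that case the integrability in (a) follows from the Strichartz bound $w\in L^{m+3}(J,L^{m(m+3)}(\RR^3))$ \cite{GV} and from
$$\|r|w|^p\|_{L^m(dr)}\lesssim\|r^aw\|_{L^\infty}^{m-2}\|w\|_{L^{m(m+3)}(\RR^3)}^{m+3}.$$

\subsection{Reduction to one space dimension}
Extend $w$ evenly to $r\in\RR$, and set
$$v=rw,\quad A=(\partial_t+\partial_r)v,\quad F=\iota r|w|^{p-1}w,\quad G=\frac{r^2|w|^{p+1}}{p+1},\quad z=|r|^a|w|.$$
Then $v$ and $F$ are odd in $r$, $|F|=z^p|r|^{-1-a}$, and $(p+1)G=z^{p+1}|r|^{-2a}$. We have $A\in C(\Imax,L^m(\RR))$ and $\|A(t)\|_{L^m}\approx\|\vec w(t)\|_{\LLL^m}$. Reversing time replaces $A(t,r)$ by $A(-t,-r)$. The equation reads $(\partial_t-\partial_r)A=F$, that is,
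\begin{equation}\label{transport}
A(t,r)=A(t',r+t-t')+\int_{t'}^tF(\tau,r+t-\tau)\,d\tau .
\end{equation}
We choose the representative of $A$ for which this holds along almost every line $t+r=\text{const}$. By parity,
\begin{equation}\label{vA}
v(t,r)=\frac12\int_{-r}^rA(t,\sigma)\,d\sigma .
\end{equation}
Hence $z(t,r)\leq\|A(t)\|_{L^m(-|r|,|r|)}$, and $t\mapsto|r|^aw(t,\cdot)$ is continuous with values in the bounded continuous functions that vanish at $r=0$.

Since $F$ is odd, \eqref{transport} and \eqref{vA} give, for $t'\leq t$ and $r>0$,
\begin{equation}\label{Duhamel}
v(t,r)=\frac12\int_{t-t'-r}^{t-t'+r}A(t',\sigma)\,d\sigma+\frac12\iint_{D(t',t,r)}F(\tau,\sigma)\,d\sigma\,d\tau,
\end{equation}
where $D(t',t,r)=\{t'\leq\tau\leq t,\ |t-\tau-r|\leq\sigma\leq t-\tau+r\}$. For fixed $\sigma$, the section of this set has length at most $2\min(r,\sigma)$. As $p\beta<a<1$, it follows that
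\begin{equation}\label{kernel}
z\leq Z\,(1+\sigma/r)^\beta\ \text{ on }D(t',t,r)\quad\Longrightarrow\quad r^{a-1}\iint_{D(t',t,r)}|F|\lesssim Z^p .
\end{equation}

\begin{rem}\label{R:pos}
Let $\iota=+1$, and assume that the free wave with data $(w_0,w_1)$ satisfies $|x|^aw_L\geq-\delta$ for $t\geq0$. Let $Z(t)$ be the supremum of the negative part of $|x|^aw$ on $[0,t]\times\RR^3$. By \eqref{Duhamel} with $t'=0$ and the proof of \eqref{kernel}, $Z(t)\leq\delta+CZ(t)^p$. If $\delta$ is small, continuity gives $Z\leq2\delta$, and Corollary \ref{C1} applies.
\end{rem}

For $J=[t',t'']\subset\Imax$, define
\begin{equation}\label{defg}
g(s)=|A(t',s-t')|+\int_J|F(\tau,s-\tau)|\,d\tau .
\end{equation}
Then $g\in L^m(\RR)$, and $|A(t,r)|\leq g(t+r)$ for $t\in J$. By \eqref{vA}, $|w(t,r)|$ is at most the mean of $g$ on $[t-|r|,t+|r|]$. Thus
\begin{equation}\label{maxbound}
|w(t,r)|\leq\min\big(\MMM g(t),\ \MMM g(t+r),\ \|g\|_{L^m}|r|^{-a}\big),\qquad t\in J .
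\end{equation}
We will combine this with the following formula, valid for $-1<\gamma<ak-1$:
\begin{equation}\label{elem}
\int_0^\infty r^\gamma\min(B,Nr^{-a})^k\,dr=C_{\gamma,k}\,N^{m(\gamma+1)}B^{k-m(\gamma+1)} .
\end{equation}

Finally, we have the local conservation law
\begin{equation}\label{law}
\partial_t\Big(\frac{A^2}2-\iota G\Big)=\partial_r\Big(\frac{A^2}2+\iota G\Big)+\iota(p-1)\frac Gr\qquad\text{in }\mathcal D'(\Imax\times\RR).
\end{equation}
Indeed, $(\partial_t-\partial_r)A^2=2FA$ by \eqref{transport}, and for $r\neq0$ the chain rule gives $\iota FA=(\partial_t+\partial_r)G+(p-1)G/r$. By \eqref{maxbound} and \eqref{elem} with $(\gamma,k)=(1,p+1)$, the function $G/|r|$ is locally integrable. The error made by cutting off $|r|\leq\lambda$ therefore tends to $0$ with $\lambda$.

\subsection{Local energies}
For $R>0$ and an interval $J\subset\Imax$, define the scale-invariant quantities
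\begin{gather*}
\mu(t,R)=\Big(R^{2a-1}\int_{-R}^RA(t,r)^2\,dr\Big)^{1/2},\qquad
\mu^*(t,R)=\sup_{r>0}\ \mu(t,r)\min\Big(\frac rR,\frac Rr\Big)^{\kappa},\\
\EEE(t,R)=R^{2a-1}\int_\RR e^{-\frac{|r|}{200R}}(A^2+G)\,dr,\qquad
\bE(J,R)=R^{2a-2}\int_J\int_{-R}^R(A^2+G)\,dr\,dt .
\end{gather*}

\begin{lem}\label{L:mu}
Let $t\in\Imax$.
\begin{enumerate}[(a)]
\item $z(t,R)\leq\mu(t,R)\lesssim\|\vec w(t)\|_{\LLL^m}$.
\item $\int_0^\infty\mu^*(t,R)^q\,\frac{dR}R\lesssim\|\vec w(t)\|_X^q$, for both choices of $(X,q)$.
\item $\mu^*(t,R)\to0$ as $R\to\infty$. If $\vec w(t)\in\dot H^1\times L^2$, then $\mu^*(t,R)=O(R^{-\kappa})$.
\item If $\mu^*(t,R)\leq\eps\leq1$ and $R'\geq R$, then $\EEE(t,R')\lesssim\eps^2(R'/R)^\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit $t$. Point (a) follows from \eqref{vA} and H\"older's inequality.

Since $\mu(r)\leq2\mu(r')$ for $r\leq r'\leq2r$, we have
$$\mu^*(R)^q\lesssim\int_0^\infty\mu(r)^q\min(r/R,R/r)^{q\kappa}\,\frac{dr}r .$$
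It is thus enough to prove (b) for $\mu$. If $q=2$, then
$$\int_0^\infty\mu(R)^2\frac{dR}R\approx\int_\RR|r|^{2a-1}A^2\,dr\lesssim\int_{\RR^3}|x|^{2-2s_c}\Big(|\partial_tw|^2+|\nabla w|^2+\frac{w^2}{|x|^2}\Big)dx,$$
and we use Hardy's inequality $\||x|^{-s}f\|_{L^2}\lesssim\|f\|_{\dot H^s}$ with $s=s_c-1$ and $s=s_c$. If $q=m$, then $\mu(R)^m/R=(R^{-1}\int_{-R}^RA^2)^{m/2}$, and we use the boundedness of the averaging operator on $L^{m/2}(0,\infty)$.

The limit in (c) follows from (b), since $\mu^*(R)\leq2\mu^*(R')$ for $R\leq R'\leq2R$. For finite energy, $A\in L^2$, so that $\mu(r)\lesssim_w\min(1,r^{a-1/2})$, and $\mu^*(R)\leq R^{-\kappa}\sup_r r^\kappa\mu(r)\lesssim_wR^{-\kappa}$.

For (d), note that $z(r)\leq\mu(r)\leq\eps\max(r/R,R/r)^\kappa$. Since $\beta<1-2a$, this gives
$$\int_{-\sigma}^\sigma(A^2+G)\,dr\lesssim\eps^2\sigma^{1-2a}(\sigma/R)^\beta,\qquad\sigma\geq R .$$
We conclude by summing over $\sigma=2^jR'$, $j\geq0$, against the exponential weight.
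\end{proof}

\subsection{Two smallness criteria}

\begin{lem}\label{L:scat}
There is $\delta_1>0$ with the following property. Let $t'\in\Imax$ and $K\geq0$, with $K=0$ if $T_+=\infty$. Assume that at each point of $[t',T_+)\times(0,\infty)$ one has $z\leq\delta_1$ or $z^{p-1}\leq Kr$. Then $T_+=\infty$ and $w$ scatters forward in time.
\end{lem}

\begin{proof}
If $K>0$, we increase $t'$ so that $K(T_+-t')\leq\delta_1^{p-1}$. Define $g$ by \eqref{defg}, for some $t''<T_+$. On the line $\tau+r=s$, \eqref{maxbound} gives
$$|F(\tau,r)|\leq|r|\min\big(\MMM g(s),\delta_1|r|^{-a}\big)^p+K\,\MMM g(s).$$
Integrating along this line and using \eqref{elem} with $(\gamma,k)=(1,p)$, we get
$$g(s)\leq|A(t',s-t')|+C\delta_1^{p-1}\MMM g(s).$$
If $\delta_1$ is small, the maximal inequality yields $\|g\|_{L^m}\leq2\|A(t')\|_{L^m}$. By monotone convergence, this remains true for $t''=T_+$. Now \eqref{maxbound} and \eqref{elem}, with $(\gamma,k)=(m,pm)$ and $(2,4m)$, show that
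$$\|F(t)\|_{L^m}+\|w(t)\|_{L^{4m}(\RR^3)}^{4m}\lesssim_w(\MMM g(t))^m,\qquad t'\leq t<T_+ .$$
The right-hand side is integrable, and Proposition \ref{P:LWP} (b) applies.
\end{proof}

The second criterion propagates smallness into a forward cone.

\begin{lem}\label{L:cone}
Let $\delta>0$ be small. Let $t_*<t_0$ belong to $\Imax$, and let $R\in(0,\infty]$ satisfy $T_+-t_0\leq3R$. Assume that
\begin{enumerate}[(i)]
\item $\|A(t_*,\cdot-t_*)\|_{L^m(t_0,t_0+6R)}\leq\delta$;
\item $z(t,r)\leq\delta(1+r/R)^\beta$ if $t_*\leq t<T_+$, $r\geq|t-t_0|$ and $t+r\leq t_0+6R$.
\end{enumerate}
Then $z(t,r)\leq2\delta$ for $t<T_+$ and $0\leq r\leq t-t_0$.
\end{lem}

\begin{proof}
Let $Z(t)$ be the supremum of $z(\tau,\sigma)$ over $0\leq\sigma\leq\tau-t_0$, $\tau\leq t$. It is continuous, and $Z(t_0)=0$. Let $0<r\leq t-t_0$, so that $r\leq3R$. On $D(t_*,t,r)$ we have
$$t_0\leq t-r\leq\tau+\sigma\leq t+r\leq t_0+6R .$$
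A point of this set therefore satisfies either $\sigma\leq\tau-t_0$ or the conditions in (ii). Hence $z\leq(Z(t)+3\delta)(1+\sigma/r)^\beta$ on $D(t_*,t,r)$. By \eqref{Duhamel}, (i) and \eqref{kernel},
$$Z(t)\leq\delta+C(Z(t)+3\delta)^p,$$
and the result follows by continuity.
\end{proof}

From now on $\delta\in(0,1/2)$ is fixed, depending only on $p$, so that Lemma \ref{L:cone} holds and
\begin{equation}\label{delta}
2\delta\leq\delta_1,\qquad p\delta^{p-1}\leq a/2,\qquad(\delta/2)^p\leq a\delta/16 .
\end{equation}

\section{Space-time bounds from the energy at one time}\label{S:energy}

\subsection{Averaged energy}

\begin{prop}\label{P:avg}
Let $J$ be the interval with endpoints $t_1$ and $t_1\pm R$, and assume that $t_1$ and $t_1\pm6R$ belong to $\Imax$ (with the same sign). Then $\bE(J,R)\lesssim\EEE(t_1,R)$.
\end{prop}

\begin{proof}
By the symmetries of the equation we may assume $J=[0,1]$, $[0,6]\subset\Imax$ and $w\neq0$. Let $\chi=e^{-|r|/200}$ and
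$$Q(t)=\int_\RR\chi(A^2+G),\qquad E(t)=\int_\RR\chi\Big(\frac{A^2}2-\iota G\Big),\qquad\mathcal I(t)=\int_0^tQ .$$
We must show that $\mathcal I(1)\lesssim Q(0)$. By \eqref{law} and parity, $E'=-\frac12\int\chi'A^2$, so that $|E'|\leq Q/400$. If $\iota=-1$, then $E\approx Q$ and Gronwall's lemma concludes the proof.

Assume $\iota=+1$, and let $y(t)=\int\chi v^2$. An integration by parts gives $y\lesssim\int\chi(\partial_rv)^2$, whence $y(0)+|y'(0)|\lesssim Q(0)$. Since $v(t,0)=0$ and $\chi''\geq0$ for $r\neq0$, the equation $\partial_{tt}v=\partial_{rr}v+F$ gives
$$y''\geq2\int\chi\big((\partial_tv)^2-(\partial_rv)^2+(p+1)G\big).$$
By parity, $\int\chi A^2=\int\chi((\partial_tv)^2+(\partial_rv)^2)$. Using $8E(t)\leq4Q(0)+\mathcal I(t)/50$, we obtain
\begin{align*}
y''&\geq\int\chi\big(6(\partial_tv)^2+2(\partial_rv)^2+(2p-6)G\big)-8E\\
&\geq5\int\chi(\partial_tv)^2+Q-4Q(0)-\frac{\mathcal I}{50}.
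\end{align*}
Integrating over $[0,t]$, with $t\leq6$, we find
\begin{equation}\label{Ibound}
\mathcal I(t)\leq2y'(t)+CQ(0).
\end{equation}
Substituting back, $y''\geq5\int\chi(\partial_tv)^2-y'/25-C_1Q(0)$. Let $Y=y+100C_1Q(0)$ and $\theta=y'/Y$. Since $(y')^2\leq4Y\int\chi(\partial_tv)^2$,
$$\theta'\geq\frac{\theta^2}4-\frac\theta{25}-\frac1{100}\qquad\text{on }[0,6].$$
Thus $\theta'\geq\theta^2/5$ whenever $\theta\geq1$. If $\theta(t)\geq1$ for some $t\leq1$, then $\theta$ becomes infinite no later than $t+5\leq6$, which is impossible. Hence $\theta<1$ on $[0,1]$, so $y'(1)\leq Y(1)\leq eY(0)\lesssim Q(0)$. We conclude by \eqref{Ibound}.
\end{proof}

\subsection{Pointwise bounds}

\begin{lem}\label{L:point}
Let $r>0$, and let $J\subset\Imax$ be a compact interval of length at least $r/2$. Then $z(t,r)\lesssim\bE(J,2r)^{1/2}+\bE(J,2r)$ for all $t\in J$.
\end{lem}

\begin{proof}
We may assume $r=1$ and, after shrinking $J$, that $|J|=1/2$. Choose $t'\in J$ with $\mu(t',2)^2\lesssim\bE(J,2)$. Reversing time if necessary, $t'\leq t$. Then $D(t',t,1)\subset J\times[1/2,3/2]$, and on this set $|F|\approx G^{p/(p+1)}$. By \eqref{Duhamel} and H\"older's inequality, $z(t,1)\lesssim\mu(t',2)+\bE(J,2)^{p/(p+1)}$.
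\end{proof}

Combining Lemma \ref{L:mu} (d), Proposition \ref{P:avg} at scale $5r$, and Lemma \ref{L:point}, we obtain:

\begin{cor}\label{C:far}
Assume $\mu^*(t_1,R)\leq\eps\leq1$ and $r\geq R/2$. Let $J$ be the interval with endpoints $t_1$ and $t_1\pm5r$, and assume $t_1\pm30r\in\Imax$. Then
$$\bE(J,5r)\lesssim\eps^2(r/R)^\beta\qquad\text{and}\qquad\sup_{t\in J}z(t,r)\lesssim\eps(r/R)^\beta .$$
\end{cor}

Between $t_1$ and a finite blow-up time we use the following bound instead.

\begin{lem}\label{L:short}
Assume $T_+-t_1\leq R$ and $\mu^*(t_1,R)\leq\eps$, with $\eps$ small. Then $z(t,r)\lesssim\eps(r/R)^\kappa$ for $t_1\leq t<T_+$ and $r\geq R+t-t_1$.
\end{lem}

\begin{proof}
Let $Y(t)$ be the supremum of $(\sigma/R)^{-\kappa}z(\tau,\sigma)$ over $t_1\leq\tau\leq t$, $\sigma\geq R+\tau-t_1$. It is continuous, and $Y(t_1)\leq\eps$. For $(t,r)$ as in the statement, the triangle $D(t_1,t,r)$ lies in this region and in $\{r/2\leq\sigma\leq2r\}$, and its area is at most $R^2$. By \eqref{Duhamel},
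$$z(t,r)\lesssim\mu(t_1,2r)+(R/r)^2(r/R)^{p\kappa}Y(t)^p .$$
Hence $Y\lesssim\eps+Y^p$, and $Y\lesssim\eps$ by continuity.
\end{proof}

\section{Regular times}\label{S:regular}

\subsection{Result}
We say that $t_0$ is \emph{regular at scale $R$} if
$$z(t,r)\leq\delta\qquad\text{for }|t-t_0|\leq r\leq R/2 .$$

\begin{prop}\label{P:reg}
There is $\eps_0>0$ with the following property. Let $J\subset\Imax$ be a compact interval of length $3R$, and $J'$ its middle third. Assume $\bE(J,3R)\leq\eps^2$, where $0<\eps\leq\eps_0$.
\begin{enumerate}[(a)]
\item If $\iota=-1$, then $J'$ contains a time that is regular at scale $R$.
\item If $\iota=+1$, then each $t_0\in J'$, outside a set of measure at most $C\eps R$, is regular at scale $R$ or satisfies $\Lambda(t_0)\geq c|\log\eps|^{1/p}$.
\end{enumerate}
\end{prop}

By scaling, we take $R=1$ in the proof.

\subsection{Proof in the defocusing case}
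Let $\theta(t)\geq0$ be a cutoff supported in $J$ and equal to $1$ on $J'$. Let $\chi(r)\geq0$ be a cutoff supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $0<\lambda\leq1$, test \eqref{law} against $\varphi=\theta(t)\chi(r)\max(-1,\min(1,r/\lambda))$. This gives
$$\iint\partial_r\varphi\Big(\frac{A^2}2-G\Big)+(p-1)\frac\varphi rG=\iint\partial_t\varphi\Big(\frac{A^2}2+G\Big).$$
The integrand on the left equals $\frac\theta\lambda(\frac{A^2}2+(p-2)G)$ for $|r|<\lambda$, is nonnegative for $\lambda<|r|<1$, and is $O(A^2+G)$ for $|r|>1$. Therefore
$$\frac1\lambda\int_{J'}\int_{-\lambda}^\lambda(A^2+G)\,dr\,dt\lesssim\eps^2 .$$
Multiply by $\lambda^{2a}$ and sum over $\lambda=2^{-j}$, $j\geq0$. We find $t_0\in J'$ such that
$$\int_{-\lambda}^\lambda(A^2+G)(t_0,r)\,dr\lesssim\eps^2\lambda^{1-2a}\qquad\text{for all }\lambda\in(0,1].$$
Testing \eqref{law} against even functions gives the usual energy inequality in cones. Thus, if $|t-t_0|\leq r\leq1/2$,
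$$z(t,r)^2\leq\mu(t,r)^2\lesssim r^{2a-1}\int_{-2r}^{2r}(A^2+G)(t_0,\sigma)\,d\sigma\lesssim\eps^2 .$$
This proves (a) if $\eps_0$ is small. \qed

\subsection{Stationary solutions}
In the variables $s=\log r$ and $\phi=r^aw$, the stationary focusing equation is the classical system (see e.g.\ \cite{JL})
\begin{equation}\label{ODE}
\phi'=\xi,\qquad\xi'=-(1-2a)\xi-V'(\phi),\qquad V(\phi)=\frac{|\phi|^{p+1}}{p+1}-\frac{a(1-a)}2\phi^2 .
\end{equation}
Let $H=\xi^2/2+V(\phi)$ and $h_0=(1-2a)\delta^2/256$.

\begin{lem}\label{L:ODE}
There is $C_0>0$ with the following property. If $(\phi,\xi)$ solves \eqref{ODE} with $h_0\leq H(0)\leq1$, and $M\geq1$, then there is $\ell\leq C_0M$ such that
$$\max_{[-\ell,0]}|\phi|\leq C_0M,\qquad\max_{[-\ell,0]}\phi\geq M+1,\qquad\min_{[-\ell,0]}\phi\leq-M-1 .$$
\end{lem}

\begin{proof}
We consider $s\leq0$. Since $H'=-(1-2a)\xi^2$, we have $H\geq h_0$. Hence $\xi^2+|\phi|^{p+1}\lesssim H$ and $|H'|\lesssim H$, and the solution is defined on $(-\infty,0]$.

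Let $P=\phi\xi+\frac{1-2a}2\phi^2$ and $\vartheta=\frac12+\frac1{p+1}<1$. Then $|P|\lesssim H^\vartheta$ and $P'=\xi^2-\phi V'(\phi)$. Since $\phi V'(\phi)\geq2V(\phi)$, we get $2H\leq2\xi^2-P'$, and thus
\begin{equation}\label{virODE}
\int_s^{s'}H\leq\int_s^{s'}\xi^2+CH(s)^\vartheta,\qquad s<s'\leq0 .
\end{equation}
Taking $s'=0$ and using $(1-2a)\int_s^0\xi^2\leq H(s)$, we obtain $\int_s^0H\lesssim H(s)$. By Gronwall's lemma, $H(s)\gtrsim e^{c|s|}$. Given a large constant $C_1$, there is therefore $s_1<0$ with $H(s_1)=C_1M^{p+1}$ and $|s_1|\lesssim\log(2C_1M)$. Let $\ell=|s_1|+2$. On $[-\ell,0]$ we have $H\lesssim C_1M^{p+1}$, which gives the bound on $|\phi|$.

Suppose that $\xi$ has no zero in $(s,s+1)$, where $s\leq-1$. Then
$$\int_s^{s+1}\xi^2\leq|\phi(s+1)-\phi(s)|\sup_{[s,s+1]}|\xi|\lesssim H(s)^\vartheta .$$
By \eqref{virODE}, $H(s)\lesssim H(s)^\vartheta$, that is, $H(s)\lesssim1$. If $C_1$ is large, $\xi$ thus has at least two zeros in $[s_1-2,s_1]$. At each of them $V(\phi)=H$, so that $|\phi|\geq2M$ and $\phi\xi'=-\phi V'(\phi)<0$. These zeros are simple, so $\xi'$, and hence $\phi$, has opposite signs at two consecutive ones.
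\end{proof}

\subsection{Proof in the focusing case}
Let $\eta=\eps^{1/2}$.

\medskip
\noindent\emph{Step 1. Choice of $t_0$.}
Choose $\rho\in[1/2,1]$ such that the functions
$$h_\pm(s)=A(s\mp\rho,\pm\rho)\,\mathbf 1_J(s\mp\rho)$$
satisfy $\|h_\pm\|_{L^2}\lesssim\eps$. By the maximal inequality in $L^2$,
\begin{equation}\label{good}
\MMM(|h_+|+|h_-|)(t_0)\leq\eta
\end{equation}
for all $t_0\in J'$ outside a set of measure $O(\eps)$. We fix $t_0$ satisfying \eqref{good}, and work in the triangle $\{|t-t_0|\leq r\leq\rho\}$. There, \eqref{transport} and the oddness of $F$ give
\begin{equation}\label{side}
A(t,\pm r)=h_\pm(t\pm r)+\int_r^\rho F\big(t\pm(r-\sigma),\sigma\big)\,d\sigma .
\end{equation}
The points $(t\pm(r-\sigma),\sigma)$ belong to the same triangle.

\medskip
\noindent\emph{Step 2. Oscillation in time.}
For $0<r\leq\rho$, define the continuous functions
\begin{gather*}
\bar z(r)=\max_{|t-t_0|\leq r}z(t,r),\qquad\nu(r)=\frac1r\operatorname*{osc}_{|t-t_0|\leq r}v(t,r),\\
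\Theta(r)=p\int_r^\rho\bar z^{\,p-1}\nu\,\frac{d\sigma}\sigma,\qquad\Gamma(r)=\exp\Big(p\int_r^\rho\bar z^{\,p-1}\frac{d\sigma}\sigma\Big).
\end{gather*}
The oscillation of $F(\cdot,\sigma)$ on $|t-t_0|\leq\sigma$ is at most $p\bar z(\sigma)^{p-1}\nu(\sigma)/\sigma$. Since $2\partial_tv=A(t,r)-A(t,-r)$, \eqref{side} yields
$$2|\partial_tv(t,r)|\leq|h_+(t+r)|+|h_-(t-r)|+\Theta(r).$$
Integrating over $|t-t_0|\leq r$ and using \eqref{good}, we get $\nu\leq2\eta+\Theta$, for almost every $r$ and then for every $r$ by continuity. By Gronwall's lemma,
\begin{equation}\label{osc}
\nu(r)\leq2\eta+\Theta(r)\leq2\eta\,\Gamma(r).
\end{equation}

\medskip
\noindent\emph{Step 3. An approximate stationary equation.}
For $s=\log r\leq s_\rho:=\log\rho$, let
$$\phi(s)=r^aw(t_0,r),\quad\psi(s)=r^a\int_r^\rho F(t_0,\sigma)\,d\sigma,\quad\zeta(s)=r^a\partial_rv(t_0,r)-\psi(s),$$
and $\xi=\psi-(1-a)\phi$. Then $\psi'=a\psi-|\phi|^{p-1}\phi$, and
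\begin{equation}\label{pertODE}
\phi'=\xi+\zeta,\qquad\xi'=-(1-2a)\xi-V'(\phi)-(1-a)\zeta .
\end{equation}
We have $\psi(s_\rho)=0$ and, by Lemma \ref{L:point}, $|\phi(s_\rho)|\lesssim\eps$. Since $2\partial_rv=A(t,r)+A(t,-r)$, \eqref{side} gives
$$r^{-a}|\zeta(s)|\leq\tfrac12\big(|h_+(t_0+r)|+|h_-(t_0-r)|\big)+\Theta(r).$$
We use \eqref{good} on dyadic intervals for the first term, and \eqref{osc} for the second term and for $\bar z\leq|\phi|+r^a\nu$. The result is
\begin{equation}\label{errors}
\int_s^{s_\rho}|\zeta|\lesssim\eta+\eta\int_r^\rho\sigma^{a-1}\Gamma(\sigma)\,d\sigma,\qquad\bar z(r)\leq|\phi(s)|+2\eta\,r^a\Gamma(r).
\end{equation}

\medskip
\noindent\emph{Step 4. The region where $\phi$ is small.}
Let $s_0<s_\rho$ be the largest $s$ with $|\phi(s)|=\delta/2$, and let $s_0=-\infty$ if there is none. If $\bar z\leq\delta$ on $[r,\rho]$, then $\Gamma(r)\leq r^{-a/2}$ by \eqref{delta}. If moreover $\log r\geq s_0$, then \eqref{errors} improves the bound to $\bar z(r)\leq\delta/2+2\eta<\delta$. By continuity,
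\begin{equation}\label{outer}
\bar z(r)\leq\delta\quad\text{and}\quad\Gamma(r)\leq r^{-a/2}\quad\text{for }s_0\leq\log r\leq s_\rho,\qquad\int_{s_0}^{s_\rho}|\zeta|\lesssim\eta .
\end{equation}
If $s_0=-\infty$, then $t_0$ is regular and we are done.

Assume that $s_0$ is finite. We claim that $H=\xi^2/2+V(\phi)$ satisfies
\begin{equation}\label{Hs0}
h_0\leq H(s_0)\leq1 .
\end{equation}
On $[s_0,s_\rho]$, the equation for $\psi$ and \eqref{delta} give $|\psi|\leq(\delta/2)^p/a\leq\delta/16$. Hence $|\xi|\leq\delta$, which proves the upper bound. By \eqref{pertODE} and \eqref{outer},
$$H(s_0)=(1-2a)\int_{s_0}^{s_\rho}\xi^2+O(\eta).$$
Let $s_0'$ be the first point after $s_0$ at which $|\phi|=\delta/4$. On $[s_0,s_0']$ we have $|\xi|\geq|\phi|/2-|\psi|\geq\delta/16$. Also $\int_{s_0}^{s_0'}|\xi|\geq\delta/4-C\eta\geq\delta/8$. Thus $\int_{s_0}^{s_0'}\xi^2\geq\delta^2/128$, and \eqref{Hs0} follows for small $\eps_0$.

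\medskip
\noindent\emph{Step 5. Conclusion.}
Let $M=c|\log\eps|^{1/p}$, where $c$ is chosen below and $\eps_0$ is then taken so small that $M\geq1$. Let $(\tilde\phi,\tilde\xi)$ be the solution of \eqref{ODE} that equals $(\phi,\xi)$ at $s_0$. By \eqref{Hs0}, Lemma \ref{L:ODE} applies to it on an interval $[s_0-\ell,s_0]$, with $\ell\leq C_0M$.

Let $s\in[s_0-\ell,s_0]$, and suppose that $\bar z\leq C_0M+2$ on $[e^s,e^{s_0}]$. On this interval $\Gamma(\sigma)\leq\sigma^{-a/2}e^{CM^p}$, by \eqref{outer}. Thus $\int_s^{s_0}|\zeta|\lesssim\eta e^{CM^p}$, by \eqref{errors}. The vector field in \eqref{ODE} has Lipschitz constant $O(M^{p-1})$ on $\{|\phi|\leq C_0M+2\}$. By Gronwall's lemma, with $r=e^s$,
$$|\phi(s)-\tilde\phi(s)|+2\eta\,r^a\Gamma(r)\leq\eta\,e^{C_2M^p}.$$
We choose $c$ with $C_2c^p\leq1/2$, so that the right-hand side is at most $1$. Then \eqref{errors} gives $\bar z(r)\leq C_0M+1$. By continuity, $|\phi-\tilde\phi|\leq1$ on the whole of $[s_0-\ell,s_0]$. Hence $\phi$ takes a value $\geq M$ and a value $\leq-M$, that is, $\Lambda(t_0)\geq M$. This proves (b). \qed

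\section{Proof of the theorems in the global case}\label{S:global}

\begin{prop}\label{P:global}
There is $\eps_1>0$ with the following property. Assume that $T_+=\infty$ and that $w$ does not scatter forward in time. Let $R$ and $\eps\in(0,\eps_1]$ satisfy
\begin{equation}\label{largeR}
\|A(0)\|_{L^m(R,\infty)}\leq\delta,\qquad\sup_{r\geq R}\mu^*(0,r)\leq\eps .
\end{equation}
Then $\iota=+1$, and $\Lambda\geq c|\log\eps|^{1/p}$ on $[R,2R]$ outside a set of measure at most $C\eps R$.
\end{prop}

\begin{proof}
By Corollary \ref{C:far} with $r=R$, we have $\bE([0,3R],3R)\lesssim\eps^2$. In view of Proposition \ref{P:reg}, applied with $C\eps$ in place of $\eps$, it suffices to show that no $t_0\in[R,2R]$ is regular at scale $R$.

Suppose that $t_0$ is regular, and let $t\geq0$ and $r\geq|t-t_0|$. If $r\leq R/2$, then $z(t,r)\leq\delta$. If $r\geq R/2$, then $t\leq2R+r\leq5r$, and Corollary \ref{C:far}, with $2r$ in place of $R$, gives $z(t,r)\leq C\eps\leq\delta$. Lemma \ref{L:cone}, with $t_*=0$ and infinite scale, now shows that $z\leq2\delta$ on $[t_0,\infty)\times(0,\infty)$. By Lemma \ref{L:scat}, $w$ scatters, a contradiction.
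\end{proof}

By Lemma \ref{L:mu} (c), for each $\eps>0$ the conditions \eqref{largeR} hold for all large $R$. Thus every global solution scatters if $\iota=-1$, which is the global case of Theorem \ref{T1}.

If $\iota=+1$, we apply the proposition with $R=2^j$ and sum over $j$. Since $\eps$ is arbitrarily small, this gives the first assertion of Theorem \ref{T2} (b). If the data have finite energy, Lemma \ref{L:mu} (c) allows us to take $\eps=C_wR^{-\kappa}$. Then $|\log\eps|\geq\frac\kappa2\log(2R)$ for large $R$, and the second assertion follows in the same way. \qed

\section{Proof of the theorems in the finite time blow-up case}\label{S:finite}

\subsection{Concentration at all scales}
We assume $T:=T_+<\infty$. Let $t_*=99T/100$, and fix $R_0\in(0,T/1000]$ so small that
\begin{equation}\label{R0}
\|A(t_*,\cdot-t_*)\|_{L^m(T-6R_0,T+6R_0)}\leq\delta .
\end{equation}

\begin{prop}\label{P:finite}
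There is $\eps_2>0$, depending only on $p$, with the following property. Let $0<T-t_1\leq R\leq R_0$, and assume $\mu^*(t_1,R)\leq\eps$ with $0<\eps\leq\eps_2$. Then $\iota=+1$, and $\Lambda\geq c|\log\eps|^{1/p}$ on $[t_1-2R,t_1-R]$ outside a set of measure at most $C\eps R$.
\end{prop}

\begin{proof}
We use Corollary \ref{C:far} backward in time from $t_1$. With $r=R$ it gives $\bE([t_1-3R,t_1],3R)\lesssim\eps^2$. By Proposition \ref{P:reg}, it suffices to show that no $t_0\in[t_1-2R,t_1-R]$ is regular at scale $R$.

Suppose that $t_0$ is regular. We have $t_*<t_0$ and $T-t_0\leq3R$, and \eqref{R0} implies assumption (i) of Lemma \ref{L:cone}. Let $(t,r)$ be as in assumption (ii).
\begin{itemize}
\item If $r\leq R/2$, then $z(t,r)\leq\delta$ since $t_0$ is regular.
\item If $r\geq R/2$ and $t\leq t_1$, then $t_1-t\leq2R+r\leq5r$. Moreover $r\leq T-t_*+5R\leq T/60$, so that $t_1-30r>0$. Corollary \ref{C:far} gives $z(t,r)\lesssim\eps(r/R)^\beta$.
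\item If $t\geq t_1$, then $r\geq t-t_0\geq R+t-t_1$, and Lemma \ref{L:short} gives $z(t,r)\lesssim\eps(r/R)^\kappa$.
\end{itemize}
Hence (ii) holds if $\eps_2$ is small, and $z\leq2\delta\leq\delta_1$ for $r\leq t-t_0$. For $t\geq t_1$ and $r\geq t-t_0$, Lemma \ref{L:short} gives $z^{p-1}\lesssim r/R$. By Lemma \ref{L:scat} with $t'=t_1$, we obtain $T_+=\infty$, a contradiction.
\end{proof}

\subsection{The logarithmic lower bound}
Let $t$ be close to $T$. Set $\eps=\eps_2$ if $\iota=-1$, and $\eps=\exp(-C_3(1+\Lambda^*(t))^p)$ if $\iota=+1$. For $C_3$ large, the conclusion of Proposition \ref{P:finite} with $t_1=t$ is false in both cases. Therefore
$$\mu^*(t,R)>\eps\qquad\text{for all }R\in[T-t,R_0].$$
By Lemma \ref{L:mu} (b),
$$\|\vec w(t)\|_X^q\gtrsim\eps^q\log\frac{R_0}{T-t}\geq\frac{\eps^q}2|\log(T-t)| .$$
This proves \eqref{rate} and \eqref{rateF}, and completes the proof of Theorem \ref{T1}. \qed

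\subsection{The lower bound outside an exceptional set}
It remains to prove \eqref{loglog}, and it is enough to do so for the $\LLL^m$ norm. Let $L(t)=-\log(T-t)$. For a small constant $c_1$, let
$$\BBB=\big\{t\in[0,T):\ L(t)\geq e,\ \|\vec w(t)\|_{\LLL^m}\leq c_1(\log L(t))^{1/p}\big\}.$$
This set is closed in $[0,T)$. Replacing $t$ by $\max(\BBB\cap[0,t])$, we only need to estimate $\int_{\BBB\cap[0,t]}\frac{ds}{T-s}$ when $t\in\BBB$ is close to $T$.

Let $L=L(t)$ and $\eps=L^{-1/(p-1)}$, so that $\eps^m=L^{-1/2}$. By Lemma \ref{L:mu} (b), the set of $R$ with $\mu^*(t,R)>\eps$ has measure $O(L^{1/2}\log L)$ with respect to $dR/R$. For every other $R\in[T-t,R_0]$, Proposition \ref{P:finite} gives
$$\|\vec w(s)\|_{\LLL^m}\gtrsim\Lambda(s)\gtrsim(\log L)^{1/p}$$
for $s\in[t-2R,t-R]$ outside a set of measure $C\eps R$. If $c_1$ is small, such times $s$ are not in $\BBB$. By Fubini's theorem,
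$$\int_{\BBB\cap[t-R_0,\,t-2(T-t)]}\frac{ds}{t-s}\leq\int_{T-t}^{R_0}\big|\BBB\cap[t-2R,t-R]\big|\,\frac{dR}{R^2}\lesssim_w\eps L+L^{1/2}\log L .$$
The intervals $[0,t-R_0]$ and $[t-2(T-t),t]$ contribute $O(1)$ to $\int\frac{ds}{T-s}$. Hence
$$\int_{\BBB\cap[0,t]}\frac{ds}{T-s}\lesssim_wL^{1-\frac1{p-1}},$$
and the proof of Theorem \ref{T2} is complete. \qed

\appendix

\section{Optimality of the rate}

We prove Proposition \ref{P:sharp}. The following is due to Bizo\'n, Maison and Wasserman \cite[Theorem 1 and Section 4]{BMW}; see \cite{DD} for other exponents. For odd $p\geq7$, the equation
$$(1-\rho^2)U''+\Big(\frac2\rho-2(1+a)\rho\Big)U'-a(a+1)U+U^p=0$$
has a positive solution on $[0,\infty)$, such that $U(|x|)$ is smooth on $\RR^3$, $U(1)^{p-1}<a(a+1)$, and $U$ decreases on $[1,\infty)$. The function $W(t,x)=|t|^{-a}U(|x|/|t|)$ solves the focusing equation for $t<0$.

\medskip
\noindent\emph{Step 1. Decay of the profile.}
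In the variable $s=\log\rho$, the equation is
\begin{equation}\label{profile}
(\partial_s+a)(\partial_s+a+1)U=U^p+e^{-2s}(U_{ss}+U_s).
\end{equation}
Let $U_\infty=\lim_{s\to\infty}U$. Viewing \eqref{profile} as a damped first order equation for $U_s$, we see that $(1+2a)U_s\to U_\infty^p-a(a+1)U_\infty$. This limit must vanish, so $U_\infty=0$. Equation \eqref{profile} is then a perturbation, with coefficients tending to $0$, of a linear equation with exponents $-a$ and $-a-1$. Hence $U$, $U_s$ and $U_{ss}$ are $O(e^{-a's})$ for all $a'<a$. As $pa=a+2$, the right-hand side of \eqref{profile} is $O(e^{-(a+3/2)s})$. Integrating twice, we find that $Y=(\partial_s+a)U$ satisfies $|Y|+|Y_s|\lesssim e^{-(a+1)s}$, and that $U\lesssim e^{-as}$. Since $\partial_tW=|t|^{-a-1}Y$,
\begin{equation}\label{Wbounds}
|\partial_t^j\nabla^kW(t,x)|\lesssim(|t|+|x|)^{-a-j-k},\qquad j\leq1,\quad j+k\leq2 .
\end{equation}

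\medskip
\noindent\emph{Step 2. Truncation.}
Let $\chi$ be a radial cutoff, supported in $1/2\leq|x|\leq4$ and equal to $1$ on $1\leq|x|\leq3$. By \eqref{Wbounds}, $\chi\vec W(-\tau)$ is bounded in $H^2\times H^1$, uniformly in $\tau\in(0,1/2]$. By the local theory in this space, for small $\tau$ the solution $\tilde w$ with these data at time $-\tau$ is smooth and bounded in $H^2\times H^1$ on $[-\tau,0]$. By finite speed of propagation, $\tilde w=W$ for $3/2\leq|x|\leq5/2$.

Define $w=W$ for $|x|\leq2$ and $w=\tilde w$ for $|x|\geq2$. This is a smooth solution on $[-\tau,0)$, with bounded support, and $z$ is bounded. It blows up at time $0$, because $z(t,|t|)=U(1)$ does not tend to $0$ as $t\to0$.

\medskip
\noindent\emph{Step 3. Size of the norms.}
Using a smooth dyadic partition of unity in $|x|$, write $\vec w(t)$ as a sum of $O(|\log|t||)$ pieces $f_j$, $j\geq0$, located at the scales $R_j=2^j|t|\lesssim1$. By \eqref{Wbounds} and interpolation,
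$$\|f_j\|_{\dot H^\sigma\times\dot H^{\sigma-1}}\lesssim R_j^{s_c-\sigma},\qquad1\leq\sigma\leq2 .$$
In particular $\|f_j\|_{\LLL^m}\lesssim1$. The supports have bounded overlap, so $\|\vec w(t)\|_{\LLL^m}^m\lesssim|\log|t||$. For $j\leq k$, taking $\sigma=1$ for $f_j$ and $\sigma=2s_c-1$ for $f_k$ gives
$$|\langle f_j,f_k\rangle_{\HHH^{s_c}}|\lesssim(R_j/R_k)^{s_c-1}.$$
Hence $\|\vec w(t)\|_{\HHH^{s_c}}^2\lesssim|\log|t||$. The lower bounds follow from Corollary \ref{C1}, after a translation in time. \qed

\begin{thebibliography}{99}

\bibitem{BMT} T. Barker, H. Miura and J. Takahashi, \emph{Critical norm blow-up rates for the energy supercritical nonlinear heat equation}, arXiv:2412.09876.

\bibitem{BMW} P. Bizo\'n, D. Maison and A. Wasserman, \emph{Self-similar solutions of semilinear wave equations with a focusing nonlinearity}, Nonlinearity 20 (2007); arXiv:math/0702156.

\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

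\bibitem{DD} W. Dai and T. Duyckaerts, \emph{Self-similar solutions of energy-supercritical focusing wave equations in all dimensions}, arXiv:2004.08802.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Scattering for radial, bounded solutions of focusing supercritical wave equations}, Int. Math. Res. Not. (2014), 224--258.

\bibitem{DR} T. Duyckaerts and T. Roy, \emph{Blow-up of the critical Sobolev norm for nonscattering radial solutions of supercritical wave equations on $\RR^3$}, Bull. Soc. Math. France 145 (2017); arXiv:1506.00788.

\bibitem{DY} T. Duyckaerts and J. Yang, \emph{Blow-up of a critical Sobolev norm for energy-subcritical and energy-supercritical wave equations}, Anal. PDE 11 (2018); arXiv:1703.05168.

\bibitem{GV} J. Ginibre and G. Velo, \emph{Generalized Strichartz inequalities for the wave equation}, J. Funct. Anal. 133 (1995).

\bibitem{JL} D. D. Joseph and T. S. Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. 49 (1973).

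\bibitem{KM} C. Kenig and F. Merle, \emph{Nondispersive radial solutions to energy supercritical non-linear wave equations, with applications}, Amer. J. Math. 133 (2011); arXiv:0810.4834.

\bibitem{KV} R. Killip and M. Visan, \emph{The defocusing energy-supercritical nonlinear wave equation in three space dimensions}, Trans. Amer. Math. Soc. 363 (2011), 3893--3934.

\bibitem{KS} J. Krieger and W. Schlag, \emph{Large global solutions for energy supercritical nonlinear wave equations on $\RR^{3+1}$}, arXiv:1403.2913.

\bibitem{Ler} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934).

\bibitem{Lev} H. A. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. 192 (1974).

\bibitem{MR} F. Merle and P. Rapha\"el, \emph{Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations}, Amer. J. Math. 130 (2008).

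\bibitem{Mor} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968).

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{Shen} R. Shen, \emph{Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory}, arXiv:1808.08656.

\bibitem{Sou} P. Souplet, \emph{Morrey spaces and classification of global solutions for a supercritical semilinear heat equation in $\RR^n$}, arXiv:1604.01667.

\bibitem{Str} M. Struwe, \emph{Globally regular solutions to the $u^5$ Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa 15 (1988).

\bibitem{TaoSys} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016).

\bibitem{TaoNS} T. Tao, \emph{Quantitative bounds for critically bounded solutions to the Navier--Stokes equations}, Proc. Sympos. Pure Math. 104 (2021).

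\end{thebibliography}

\end{document}
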